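\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\La}{\Lambda}
\newcommand{\wL}{\widetilde{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\mon}{\mathfrak{m}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Cluster mutations beyond Demazure weaves]{Cluster mutations beyond Demazure weaves\\
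\vspace{0.3cm}{\footnotesize -- with a proof that positive braids of infinite mutation type have non-decomposable fillings --}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
First, we prove a positivity property of decomposable Lagrangian fillings: given finitely many Lagrangian compressing disks, some essential arc in the filling crosses all their boundaries in the same direction. The proof uses the wall-crossing formula for disk surgery with coefficients in the group ring of the filling. Second, we show that cluster mutations can eliminate all such arcs whenever the quiver has infinite mutation type. Hence every positive braid link of infinite mutation type has infinitely many non-decomposable exact fillings, and they occur among the fillings that Casals and Gao attach to cluster seeds. This applies to the top positroid stratum of every Grassmannian of infinite mutation type.
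\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article shows that cluster mutation leads out of the class of Lagrangian fillings built from pinch moves. That class contains the fillings of all Demazure weaves, and thus those of all reduced plabic graphs. There are two steps. First, we show that a pinching sequence constrains how Lagrangian disks can be attached to a filling. Second, we produce sequences of mutations after which the constraint fails. The first step uses microlocal sheaves with stalks of infinite rank. The second is an argument about curves on surfaces.

\subsection{Scientific Context}
An exact Lagrangian filling is \emph{decomposable} if it can be assembled from Legendrian isotopies, births of unknots and pinch moves \cite{Cha,EHK}. Such fillings are the main source of explicit cluster seeds in contact topology \cite{GSW,CW}. For positroids, Casals, Le, Sherman-Bennett and Weng \cite[Theorem A]{CLSW} proved that the filling of a reduced plabic graph comes from a Demazure weave, and Demazure weaves describe pinching sequences \cite{CGGS,CL}. They also pointed out that weaves reach seeds that no plabic graph describes. Since Legendrian loops may be inserted at any stage, decomposable fillings already account for infinitely many seeds.

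Independently, Casals and Gao \cite{CG} constructed a filling for \emph{every} cluster seed of a positive braid link, by iterating Lagrangian disk surgeries. Their construction does not supply a pinching sequence, and one can ask whether there always is one. This is the case of positive braids in the general problem of deciding which exact Lagrangian cobordisms are decomposable, cf.~\cite[Motivating Question (3)]{BLL} and \cite{Bre}.

Non-decomposable caps were found in \cite{Lin}, and non-decomposable cobordisms between Legendrian knots in \cite{DG1,DG2,GoK,Gol,Gua}. Casals \cite{Cas} recently gave an obstruction for concordances, motivated by the candidate in \cite{CNS}. All these works concern cobordisms with a non-empty negative end. Smooth obstructions, such as the failure to be ribbon, cannot apply to the fillings of \cite{CG}, because disk surgery preserves the smooth isotopy class.

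\subsection{Main Results}
A \emph{compressing disk} for a filling $L$ is an embedded Lagrangian disk that meets $L$ cleanly along its boundary and nowhere else. The disk co-orients its boundary curve $\gamma\subset L$. For an oriented arc $g$ in $L$, let $i(g,\gamma)$ and $\ip{g}{\gamma}$ be the geometric and algebraic intersection numbers. We call $g$ \emph{positive} for $\gamma$ if $i(g,\gamma)=\ip{g}{\gamma}$. This includes the case $i(g,\gamma)=0$. Our first result holds for arbitrary Legendrian links.

\begin{mainthm}\label{thm:A}
Let $L$ be a decomposable filling, with vanishing Maslov class, of a Legendrian link in $(\bR^3,\xi_{st})$. Let $\gamma_1,\dots,\gamma_r\subset L$, $r\geq1$, be non-contractible curves that bound compressing disks. Then there is a properly embedded oriented arc $g\subset L$ such that:
\begin{itemize}
\item[(i)] $g$ is positive for every $\gamma_j$;
\item[(ii)] $i(g,\gamma_j)>0$ for at least one $j$.\hfill$\Box$
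\end{itemize}
\end{mainthm}

The arc is the cocore of a pinch move. Parallel transport along it extends to a regular function, while each negative crossing with some $\gamma_j$ would give that function a pole. Local systems of rank one only detect the inequalities $\ip{g}{\gamma_j}\geq 0$. These can always be satisfied if the $\gamma_j$ are independent in homology, so we need coefficients that see each crossing separately.

Now let $\beta$ be a positive braid word, $\La_\beta$ its Legendrian rainbow closure, and $Q_\beta$ the mutable part of its initial quiver. Let $\cL_\beta$ be the class of pairs $(L,\Gamma)$ constructed in \cite{CG}. Here $L$ is a filling of $\La_\beta$ and $\Gamma$ is a system of curves bounding compressing disks; see Theorem \ref{thm:CG}. Every cluster seed is induced by such a pair.

\begin{mainthm}\label{thm:B}
Suppose that the mutation class of $Q_\beta$ is infinite. Then it contains infinitely many quivers $Q$ such that every $(L,\Gamma)\in\cL_\beta$ with quiver $Q$ has the following properties:
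\begin{itemize}
\item[(i)] $L$ is not decomposable.
\item[(ii)] No filling with vanishing Maslov class obtained by stacking an exact Lagrangian cobordism on top of $L$ is decomposable.
\end{itemize}
In particular, $\La_\beta$ has infinitely many non-decomposable fillings that are pairwise not Hamiltonian isotopic. Each is smoothly isotopic to a decomposable filling.\hfill$\Box$
\end{mainthm}

Theorem \ref{thm:A} is proved in Section \ref{sec:positive}, using the description of pinch moves in Section \ref{sec:chords}. Theorem \ref{thm:B} is proved in Section \ref{sec:traps}. For positroids it gives the following.

\begin{cor}\label{cor:positroid}
Suppose that $(k-2)(n-k-2)>4$. Then the Legendrian link of the top positroid stratum of $\Gr(k,n)$, which is the torus link $T(k,n-k)$, has infinitely many non-decomposable fillings. None of them comes from a Demazure weave, for any braid word that represents the link.\hfill$\Box$
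\end{cor}

Examples of knots covered by Theorem \ref{thm:B} are $T(3,7)$, $T(4,5)$ and the closure of $s_1^7s_2s_1^3s_2$. The quiver of the latter is the tree $E_{10}$, which has infinite mutation type by \cite{BR}.

\begin{rmk}
We exclude decomposable fillings for the quivers of Theorem \ref{thm:B} only within $\cL_\beta$. We do not prove that no decomposable filling outside $\cL_\beta$ has the same toric chart of rank-one augmentations. That would follow if fillings were determined by their charts, in line with the injectivity conjecture in \cite{CG}. We also make no claim about quivers of finite mutation type.\hfill$\Box$
\end{rmk}

\noindent{\bf Related references}. The effect of disk surgery on local systems is due to Shende, Treumann and Williams \cite{STW}, and its non-commutative form appears in the work of Goncharov and Kontsevich \cite{GK}. We rederive the version we need. Parallel transports along arcs are studied as regular functions, in rank one, in \cite{CW}. The description of a pinch move in terms of sheaves is close to \cite{CL,Li}. What is new here is the use of these tools to obstruct pinching sequences, and the construction in Section \ref{sec:traps}.\hfill$\Box$\\

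\noindent{\bf Notation}. We write $\kk=\mathbb{F}_2$ and $[a]_+=\max(a,0)$. The curve $\gamma$ with its orientation reversed is $-\gamma$. The Dehn twist $T_\gamma$ is the one acting on homology by $\xi\mapsto\xi+\ip{\xi}{\gamma}\gamma$.\hfill$\Box$

\section{Preliminaries}

\subsection{Preliminaries on fillings}\label{ssec:fillings}
Fillings are embedded exact Lagrangian surfaces in the symplectization of $(\bR^3,\xi_{st})$, as in \cite{EHK}. We assume that their Maslov class vanishes, so they are orientable. Isotopies of fillings are compactly supported.

Identify the symplectization with $T^*M$, where $M=\bR_x\times(0,\infty)_s$. A filling $L$ of $\La$ lifts to a Legendrian surface $\wL\subset J^1M$, with front in $M\times\bR_z$. The slice of this front at height $s$ is empty for small $s$, and is a rescaled front of $\La$ for large $s$.

\begin{defn}
A filling is \emph{decomposable} if it is Hamiltonian isotopic to a concatenation of traces of Legendrian isotopies, births of standard unknots and pinch moves.\hfill$\Box$
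\end{defn}

We use only the following consequence, cf.~\cite{EHK}. After a Legendrian isotopy of $\wL$, finitely many planes $\{s=\mathrm{const}\}$ cut its front into \emph{slabs} of three types:
\begin{itemize}
\item[(I)] the trace of a Legendrian isotopy;
\item[(B)] a birth, given in a small box by $z=\pm(s-s_0-x^2)^{3/2}$;
\item[(P)] a pinch, given in a small box by $z=\pm(s-s_0+x^2)^{3/2}$.
\end{itemize}
In the last two types, the front outside the box is the trace of an isotopy.

\subsection{Preliminaries on compressing disks}\label{ssec:disks}
Consider the two-valued function $\mathrm{Re}\int_1^w\sqrt{u^2-1}\,du$ of $w\in\bC$. Modify it far from the origin, without creating critical points, so that it equals $\pm\mathrm{Re}(w^2)/2$ outside a compact set. Its $1$-jet graph is a Legendrian annulus $A_+\subset J^1\bR^2$. It is the $2$-weave with two trivalent vertices, one inner edge and four outer edges.

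Rotating by a right angle gives the mutated weave $A_-$, which agrees with $A_+$ outside a compact set. Number the four regions of the plane cyclically, so that the inner edge separates regions $1,3$ in $A_+$ and regions $2,4$ in $A_-$. The two annuli have the same two ends. The \emph{odd end} is the sheet that lies below the other over regions $1$ and $3$. The remaining one is the \emph{even end}.

We recall Lagrangian disk surgery \cite{Yau,STW} in the form given in \cite[Section 4.8]{CZ}. Let $D$ be a compressing disk for $L$, with boundary $\gamma$. After a Hamiltonian isotopy, there is a Darboux ball in which $L$ is a rescaled projection of $A_+$, the disk $D$ lies over the inner edge, and $A_+$ agrees with $A_-$ near the boundary. To obtain the ball, one views $D$ as a Lefschetz thimble and slides $L$ along it. Replacing $A_+$ by $A_-$ gives a filling $L'$, again with vanishing Maslov class. We identify $L'$ with $L$ by a diffeomorphism that is the identity outside the annulus.

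We co-orient $\gamma$ from the odd end to the even end. An orientation of $L$ then orients $\gamma$, so that a crossing in this direction contributes $+1$ to $\ip{g}{\gamma}$. The symplectic form also turns the inward normal of $D$ into a co-orientation of $\gamma$, which is the one used in \cite{STW,CG}. The two agree up to a sign that is the same for all disks. Reversing $g$ shows that this sign is irrelevant for our statements.

\begin{lem}\label{lem:box}
After Legendrian isotopies of $\wL$ and $\wL'$, there is a box in $M\times\bR_z$ outside which their fronts agree, and inside which they are rescaled copies of $A_+$ and $A_-$, with no other sheets.
\end{lem}

\begin{proof}
The Darboux ball lifts to a contact chart in which $\wL$ and $\wL'$ are rescaled copies of $A_\pm$. By the contact disk theorem \cite[Theorem 2.6.7]{Gei}, a contact isotopy turns this chart into the composition of a dilation and a translation. The part of $\wL$ outside the chart has a closed and nowhere dense front. After a small translation, cut off inside the chart, that front misses the center of the model. The annuli $A_\pm$ are invariant under dilations outside a compact set. Shrinking them towards the center is therefore a Legendrian isotopy supported in the chart. It moves the locus where they differ into an arbitrarily small box, which meets no other sheet.
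\end{proof}

A \emph{configuration} is a tuple of isotopy classes of oriented simple closed curves in a compact oriented surface with boundary. It is \emph{reduced} if $i(\gamma_j,\gamma_l)=|\ip{\gamma_j}{\gamma_l}|$ for all $j,l$. Its quiver has exchange matrix $\ip{\gamma_j}{\gamma_l}$.

\begin{defn}\label{def:mutation}
To \emph{mutate} a reduced configuration at $\gamma_l$, choose $\delta\in\{\pm1\}$. Replace $\gamma_l$ by $-\gamma_l$, apply $T_{\gamma_l}^{\delta}$ to each $\gamma_j$ with $\delta\ip{\gamma_j}{\gamma_l}>0$, and leave the other curves unchanged. A configuration is \emph{mutable} if it stays reduced under all sequences of mutations.\hfill$\Box$
\end{defn}

The two choices of $\delta$ differ by applying a Dehn twist to the whole configuration. Up to diffeomorphism, mutation is thus well defined and is an involution. It induces quiver mutation, and the rule is unchanged if the orientation of the surface is reversed.

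\begin{thm}[{\cite[Theorem 1.1 and Sections 2, 4]{CG}}]\label{thm:CG}
Let $\beta$ be a positive braid word. There is a filling of $\La_\beta$ with a reduced configuration of quiver $Q_\beta$, whose curves bound compressing disks and are oriented by them. Any sequence of mutations of this configuration is realized by successive disk surgeries. At each stage one obtains a filling $L$ of $\La_\beta$ with a reduced configuration $\Gamma$, whose curves again bound compressing disks and are oriented by them. The pair $(L,\Gamma)$ induces the corresponding mutation of the initial cluster seed.\hfill$\Box$
\end{thm}

We let $\cL_\beta$ be the class of all pairs $(L,\Gamma)$ obtained in this way. Each $\Gamma$ is mutable. The initial filling is that of a plabic fence, so it is decomposable and has vanishing Maslov class \cite{CL}. Fillings with different seeds have different toric charts, and hence are not Hamiltonian isotopic \cite[Section 1]{CG}.

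\subsection{Preliminaries on sheaves}\label{ssec:sheaves}
Let $\Sh_{\wL}$ be the dg derived category of sheaves of $\kk$-vector spaces on $M\times\bR_z$ with singular support in $\wL$. We impose no finiteness condition on stalks. Fix a height above the supports of all the isotopies in use. Restriction to the slice at that height is a functor $\res:\Sh_{\wL}\to\Sh_\La$. We need three standard facts.
\begin{itemize}
\item[(S1)] A Maslov potential determines a microlocal monodromy functor $\mon$ from $\Sh_{\wL}$ to the derived category of local systems on $L$. It is defined locally on $L$, and its stalks are the microstalks. Over $\mathbb{F}_2$ it involves no signs and no further choices \cite{STZ,Gui}.
\item[(S2)] A compactly supported Legendrian isotopy induces an equivalence of these categories, compatible with $\mon$ and $\res$. For the trace of an isotopy of links, restriction to any slice is an equivalence \cite{GKS}.
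\item[(S3)] For a filling $L$ there is a functor $\Psi$ from local systems on $L$ to $\Sh_{\wL}$ with $\mon\circ\Psi\cong\mathrm{id}$. This is sheaf quantization \cite{JT,Li}, by the method of \cite{Gui}; see also \cite[Appendix B]{CL}.
\end{itemize}
As in \cite{STZ}, we describe a sheaf by its stalks in the chambers of the front, with maps pointing upwards.

\section{Pinch Moves and Chord Maps}\label{sec:chords}

In this section we determine which sheaves on $\La$ extend down a pinching sequence. The answer is Proposition \ref{prop:chords}.

\subsection{Extension across one slab}
Let $F$ be a sheaf on the top slice of a slab of type (P). Inside the box, this slice consists of two disjoint strands. There $F$ is a diagram $F_b\to F_c\to F_t$, formed by the stalks below, between and above the strands.

\begin{defn}
The \emph{chord map} of $F$ is the composition
\[
a(F):\ \cone(F_c\to F_t)[-1]\longrightarrow F_c\longrightarrow\cone(F_b\to F_c).
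\]
It goes from the microstalk of the upper strand to that of the lower strand, and it is natural in $F$.\hfill$\Box$
\end{defn}

By the octahedral axiom, $a(F)$ is an isomorphism if and only if $F_b\to F_t$ is one.

\begin{lem}\label{lem:slab}
Restriction from a slab to its top slice is fully faithful. It is an equivalence for types (I) and (B). For type (P), its essential image consists of the sheaves $F$ for which $a(F)$ is an isomorphism. In that case $a(F)$ is the parallel transport of the microlocal monodromy along the arc $\{x=0\}$ in the box.
\end{lem}

\begin{proof}
Type (I) is (S2). In the other two types, restriction is an equivalence outside the box and on a collar of its sides. Sheaves glue, so it suffices to consider the box.

In both types, the front in the box is the product of a cusp and an interval, up to diffeomorphism. Its sheaves are the diagrams $F_b\to F_c\to F_t$ whose composition is an isomorphism. In type (B) the top slice is a standard unknot, whose sheaves are the same diagrams. In type (P) the sheaves on the top slice are all diagrams $F_b\to F_c\to F_t$. This proves the statements on restriction.

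Finally, the arc $\{x=0\}$ passes once through the cusp edge. The microlocal parallel transport through a cusp is, by construction, the connecting map $a(F)$ \cite[Section 5.1]{STZ}.
\end{proof}

\subsection{Pinching arcs}
Let $L$ be decomposable, with its front cut into slabs. The function $s$ on $L$ has a minimum in each slab of type (B), a saddle in each slab of type (P), and no other critical points. Number the saddles $1,\dots,N$ from top to bottom.

Choose a generic gradient-like vector field for $s$, and let $g_\nu$ be the ascending arc of the $\nu$th saddle. We may assume that $g_\nu$ is the arc $\{x=0\}$ in its box, oriented from the upper to the lower strand. Let $p_\nu,q_\nu\in\La$ be its initial and final points. The arcs $g_\nu$ are disjoint and cut $L$ into disks, one for each minimum.

\begin{prop}\label{prop:chords}
There are full subcategories $\Sh_\La=\cC_0\supset\cC_1\supset\dots\supset\cC_N$ and maps
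\[
a_\nu(F):\mon(F)_{p_\nu}\longrightarrow\mon(F)_{q_\nu},
\]
natural in $F\in\cC_{\nu-1}$, with the following properties.
\begin{itemize}
\item[(i)] An object $F\in\cC_{\nu-1}$ lies in $\cC_\nu$ if and only if $a_\nu(F)$ is an isomorphism.
\item[(ii)] If $F\cong\res(G)$ with $G\in\Sh_{\wL}$, then $F\in\cC_N$, and $a_\nu(F)$ is the parallel transport of $\mon(G)$ along $g_\nu$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\cC_\nu$ consist of the sheaves that extend downwards across the $\nu$th pinch. By Lemma \ref{lem:slab}, the extension is unique and functorial, and it continues as far as the top slice of the next pinch.

For $F\in\cC_{\nu-1}$, define $a_\nu(F)$ using this extension. Transport from $p_\nu$ down along $g_\nu$ to the upper strand, apply the chord map, and transport from the lower strand up along $g_\nu$ to $q_\nu$. Both properties follow from Lemma \ref{lem:slab}.
\end{proof}

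\section{Pinching Arcs are Positive}\label{sec:positive}

This section proves Theorem \ref{thm:A}. Throughout, $D$ is a compressing disk for $L$ with non-contractible boundary $\gamma$, and $L'$ is the result of surgery along $D$. The functor $\Psi$ is the one given by (S3) for $L'$.

\subsection{Disk surgery in arbitrary rank}

\begin{prop}\label{prop:flip}
Let $V'$ be a local system of $\kk$-vector spaces on $L'$, with monodromy $t$ around $\gamma$. Suppose that $1+t$ is invertible. Then there exists $G\in\Sh_{\wL}$ such that:
\begin{itemize}
\item[(i)] $\res(G)\cong\res(\Psi(V'))$, and $V:=\mon(G)$ is identified with $V'$ outside the surgery annulus, compatibly with this isomorphism.
\item[(ii)] The parallel transport of $V$ across the annulus, in the positive direction, is that of $V'$ composed with $t^e(1+t)$, for some integer $e$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{lem:box} and (S2), we may assume that the fronts differ only in a box, where they are $A_+$ and $A_-$. A sheaf in the box is a commutative diagram $F_b\to F_j\to F_t$, $j=1,\dots,4$. Here $F_j$ is the stalk between the two sheets over region $j$. The singular support condition says that the square attached to each edge of the weave is cartesian \cite{STZ,TZ,CZ}.

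Set $U=\cone(F_b\to F_t)$ and $U_j=\cone(F_b\to F_j)$. Over region $j$, the microstalks of the lower and upper sheets are $U_j$ and $U/U_j$. For $\Psi(V')$ they all lie in one degree, so we regard the $U_j$ as subspaces of a vector space $U$. An edge between regions $j$ and $l$ imposes $U=U_j\oplus U_l$. The parallel transports across it are the projections $U_j\to U/U_l$ and $U_l\to U/U_j$.

In $A_-$ we have $U=U_2\oplus U_4$. The outer edges show that $U_1$ and $U_3$ are the graphs of isomorphisms $f_1,f_3:U_2\to U_4$. The monodromy around the even end is
\[
U_2\to U/U_3\leftarrow U_4\to U/U_1\leftarrow U_2,
\]
which equals $f_1^{-1}f_3$. Thus $f_1^{-1}f_3=t^{\pm1}$.

The point with microstalk $U_1$ lies on the odd end, and the point with microstalk $U/U_3$ lies on the even end. They are joined in $A_-$ by the path $U_1\to U/U_4\leftarrow U_2\to U/U_3$. Its parallel transport sends $u+f_1u$ to the class of $u$, for $u\in U_2$. On the other hand, the projection $U_1\to U/U_3$ is
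\begin{equation}\label{eq:flip}
u+f_1u\longmapsto (1-f_3^{-1}f_1)\,u=(1+t^{\mp1})\,u \pmod{U_3}.
\end{equation}
This map is invertible by hypothesis, so $U=U_1\oplus U_3$. Hence the same diagram defines a sheaf in the box with singular support in $A_+$. The two sheaves coincide near the boundary of the box. Gluing the new one to the rest of $\Psi(V')$ gives $G$ and proves (i).

In $A_+$, the map \eqref{eq:flip} is the parallel transport across the inner edge, from the odd end to the even end. Two paths across the annulus with the same endpoints differ by a power of $\gamma$, which proves (ii).
\end{proof}

\subsection{An ingredient from free groups}
Let $\pi$ be the fundamental group of the component of $L'$ containing $\gamma$. It is free, so it admits a bi-invariant total order. The series $\sum c_hh$ with $h\in\pi$, $c_h\in\kk$ and well-ordered support form a skew field $K$ \cite{Neu}. It contains the group ring $R=\kk[\pi]$.

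Left multiplication makes $R\subset K$ an inclusion of local systems on this component. We extend them by zero to the other components. The class $t\in\pi$ of $\gamma$ is non-trivial, so $1+t$ is invertible in $K$. Its inverse is a series with infinitely many terms, all powers of $t$. Let $V$ be the local system on $L$ given by Proposition \ref{prop:flip} for $V'=K$. Its stalks along $\La$ contain the stalks of $R$.

\begin{lem}\label{lem:pole}
Let $g\subset L$ be a properly embedded oriented arc, and let $\tau_g$ be the parallel transport of $V$ along $g$.
\begin{itemize}
\item[(i)] If $i(g,\gamma)=0$, then $\tau_g$ maps $R$ bijectively to $R$.
\item[(ii)] If $\tau_g(R)\subset R$, then $g$ is positive for $\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $g$ lies in the component of $\gamma$, and that it crosses $\gamma$ in exactly $d=i(g,\gamma)$ points. By Proposition \ref{prop:flip}, $\tau_g$ is left multiplication by an element
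\[
\omega=h_d\,b_d\,h_{d-1}\cdots h_1\,b_1\,h_0\in K,\qquad h_j\in\pi.
\]
Here $b_j=1+t$ if the $j$th crossing is positive, and $b_j=(1+t)^{-1}$ if it is negative. Powers of $t$ have been absorbed into the $h_j$. For $d=0$ this gives (i).

We claim that the elements $h_dt^{n_d}h_{d-1}\cdots h_1t^{n_1}h_0$ are pairwise distinct for $(n_1,\dots,n_d)\in\mathbb{Z}^d$. Each corresponds to the path obtained from $g$ by going around $\gamma$ a given number of times at each crossing. Lift these paths to the universal cover, with a common initial point. The lifts of $\gamma$ are disjoint lines with a dual tree. Since $g$ and $\gamma$ bound no bigon, each lifted path crosses a sequence of lines $\lambda_1,\dots,\lambda_d$ that does not backtrack in the tree. This sequence is therefore determined by the endpoint of the path.

Suppose that two tuples first differ in position $j$. The two paths then have the same $\lambda_j$, and their next segments differ by a non-trivial deck transformation $\theta$ that preserves $\lambda_j$. If $j=d$, their endpoints differ because $\theta$ acts freely. If $j<d$, we use that $t$ is not a proper power, as $\gamma$ is simple. Maximal cyclic subgroups of a free group are malnormal, so $\theta$ preserves no other lift of $\gamma$. The two paths thus have different lines $\lambda_{j+1}$, and again their endpoints differ. This proves the claim.

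It follows that no cancellation occurs when $\omega$ is expanded. If some crossing is negative, then $\tau_g(1)=\omega$ has infinite support and does not lie in $R$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Let $g_1,\dots,g_N$ be the pinching arcs of Section \ref{sec:chords}. Fix $\gamma\in\{\gamma_1,\dots,\gamma_r\}$. These arcs are disjoint and cut $L$ into disks, while $\gamma$ is not contractible. Hence there is a smallest index $\nu(\gamma)$ with $i(g_{\nu(\gamma)},\gamma)>0$. We claim that $g_{\nu(\gamma)}$ is positive for $\gamma$.

Perform surgery along a disk bounded by $\gamma$, and set
\[
F_R=\res(\Psi(R)),\qquad F_K=\res(\Psi(K)).
\]
There is a morphism $F_R\to F_K$ in $\Sh_\La$ that induces the inclusion $R\subset K$ on microstalks. By Proposition \ref{prop:flip}, $F_K$ is also the restriction of a sheaf on $\wL$ with microlocal monodromy $V$. Proposition \ref{prop:chords}(ii) gives $F_K\in\cC_N$ and $a_\nu(F_K)=\tau_{g_\nu}$ for every $\nu$.

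Suppose that $F_R\in\cC_{\nu-1}$. By naturality, $\tau_{g_\nu}$ maps $R$ into $R$, and its restriction is $a_\nu(F_R)$. If $\nu<\nu(\gamma)$, this restriction is bijective by Lemma \ref{lem:pole}(i), so $F_R\in\cC_\nu$. By induction, $F_R\in\cC_{\nu(\gamma)-1}$. Hence $\tau_{g_{\nu(\gamma)}}(R)\subset R$, and Lemma \ref{lem:pole}(ii) proves the claim.

Now let $\nu=\min_j\nu(\gamma_j)$ and $g=g_\nu$. If $\nu(\gamma_j)=\nu$, then $g$ is positive for $\gamma_j$ and $i(g,\gamma_j)>0$. If $\nu(\gamma_j)>\nu$, then $i(g,\gamma_j)=0$.\hfill$\Box$

\section{Mutations that Trap Every Arc}\label{sec:traps}

This section proves Theorem \ref{thm:B}. Let $S$ be a compact oriented surface, each of whose components has boundary. The configurations that violate Theorem \ref{thm:A} are the following.

\begin{defn}
A configuration of three curves in $S$ is a \emph{trap} if the following holds for every compact oriented surface $S'\supset S$. Any properly embedded oriented arc in $S'$ that is positive for all three curves has geometric intersection zero with each of them.\hfill$\Box$
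\end{defn}

This property is invariant under diffeomorphisms, and under reversing the orientation of $S$.

For two intersecting curves $x,y$ in minimal position, let $\Sigma(x,y)$ be the subsurface they fill. It is a regular neighborhood of $x\cup y$ together with the complementary disks. Up to isotopy, it is the smallest essential subsurface containing both curves. Every loop in it is homotopic into the graph $x\cup y$.

\subsection{Alternating mutations}\label{ssec:alternating}
Let $(x,y,c)$ be a mutable configuration with $m:=|\ip{x}{y}|\geq3$. Assume that $c$ has non-zero algebraic intersection with $x$ or $y$. We mutate alternately at the first two curves, always choosing the sign $\delta$ so that $c$ does not change.

Orient $S$ so that $\ip{y}{x}=m$, and put $P=-\ip{c}{x}$ and $P'=-\ip{c}{y}$. A \emph{step} is the mutation at $x$ followed by the exchange of the first two curves. It replaces $(x,y)$ by $(T_xy,-x)$ if $P\geq0$, and by $(y,-x)$ if $P<0$. A step preserves $\ip{y}{x}=m$ and $\Sigma(x,y)$. It acts on the intersection numbers by
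\[
(P,P')\longmapsto(P'+m[P]_+,\,-P).
\]
We may also \emph{swap}, that is, exchange $x$ with $y$ and reverse the orientation of $S$. This acts by $(P,P')\mapsto(-P',-P)$.

\begin{lem}\label{lem:standard}
After finitely many steps and swaps, determined by the intersection numbers, we have $P>0$ and $-P\leq P'\leq0$.
\end{lem}

\begin{proof}
If $P>0>P'$, the inequalities hold either before or after a swap. If $P>0$ and $P'\geq0$, they hold after one step. If $P\leq0$ and $P'<0$, a swap leads to the previous case. If $P\leq0\leq P'$, then $(P,P')\neq(0,0)$, and one or two steps lead to that case as well.
\end{proof}

Assume these inequalities from now on. Define
\[
\alpha_0=-y,\qquad \alpha_1=x,\qquad \alpha_{n+1}=-T_{\alpha_n}(\alpha_{n-1}),\qquad P_n=-\ip{c}{\alpha_n}.
\]
By induction, $\ip{\alpha_n}{\alpha_{n-1}}=m$ and $[\alpha_{n+1}]=m[\alpha_n]-[\alpha_{n-1}]$. Hence $P_{n+1}=mP_n-P_{n-1}$. Since $0\leq P_0\leq P_1$ and $P_1>0$, we get $P_{n+1}\geq2P_n>0$ for $n\geq1$. Therefore $n-1$ further steps produce the configuration
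\[
(\alpha_n,\,-\alpha_{n-1},\,c),\qquad\text{with } P_n\to\infty.
\]

Set $\Sigma=\Sigma(x,y)$ and $\varphi=T_{\alpha_1}T_{\alpha_0}$. The relation $T_{\alpha_{n+1}}=T_{\alpha_n}T_{\alpha_{n-1}}T_{\alpha_n}^{-1}$ shows that $\varphi=T_{\alpha_n}T_{\alpha_{n-1}}$ for all $n\geq1$. In particular,
\begin{equation}\label{eq:phi}
\varphi(\alpha_{n-1})=-\alpha_{n+1}.
\end{equation}

\begin{lem}\label{lem:trap}
Suppose that $c$ can be isotoped into $\Sigma$. Then $(\alpha_n,-\alpha_{n-1},c)$ is a trap for all large $n$.
\end{lem}

\begin{proof}
The intersection form on $H_1(\Sigma;\bQ)$ is non-degenerate on the span of $[\alpha_0]$ and $[\alpha_1]$. Let $c^\perp$ be the component of $[c]$ orthogonal to this span. Pairing with $\alpha_n$ and $\alpha_{n-1}$ gives
\begin{equation}\label{eq:c}
[c]=c^\perp-\frac{P_{n-1}}{m}\,[\alpha_n]-\frac{P_n}{m}\,[-\alpha_{n-1}].
\end{equation}
Represent $c^\perp$ by a rational cycle on the graph $\alpha_0\cup\alpha_1$, and by another on $\alpha_1\cup\alpha_2$. Let $C$ bound the absolute values of their coefficients. The map $\varphi$ fixes $c^\perp$. By \eqref{eq:phi}, $c^\perp$ is then represented on every graph $\alpha_{n-1}\cup\alpha_n$ by a cycle with coefficients bounded by $C$.

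Let $g\subset S'$ be positive for the three curves, and put $u=i(g,\alpha_n)$ and $v=i(g,\alpha_{n-1})$. All crossings of $\alpha_n$ and $\alpha_{n-1}$ have the same sign, so these curves remain in minimal position in $S'$. We can therefore isotope $g$ so that it meets $\alpha_{n-1}\cup\alpha_n$ transversely in $u+v$ points. This gives $|\ip{g}{c^\perp}|\leq C(u+v)$.

Positivity means that $\ip{g}{\alpha_n}=u$ and $\ip{g}{-\alpha_{n-1}}=v$. Thus \eqref{eq:c} yields
\[
0\ \leq\ \ip{g}{c}\ \leq\ \Big(C-\frac{P_{n-1}}{m}\Big)u+\Big(C-\frac{P_n}{m}\Big)v.
\]
If $P_{n-1}>mC$, this forces $u=v=0$. As $c$ is homotopic into $\alpha_{n-1}\cup\alpha_n$, we also have $i(g,c)=0$.
\end{proof}

\subsection{An ingredient from the curve complex}
We next arrange the hypothesis of Lemma \ref{lem:trap}, for a different choice of the third curve. We use the following standard results.
\begin{itemize}
\item[(C1)] If two curves fill $\Sigma$ and meet in $m\geq3$ points, then the product of their Dehn twists is pseudo-Anosov on $\Sigma$. Indeed, its trace in Thurston's construction is $2-m^2$ \cite[Theorem 14.1]{FM}.
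\item[(C2)] The orbits of a pseudo-Anosov map go to infinity in the curve graph of $\Sigma$ \cite{MM1}.
\item[(C3)] A curve in $S$ that cannot be isotoped off $\Sigma$ has a subsurface projection to this curve graph. Disjoint curves have projections at uniformly bounded distance \cite[Section 2]{MM2}.
\end{itemize}

\begin{lem}\label{lem:fill}
For all large $n$, the subsurface $\Sigma$ can be isotoped into $\Sigma(\alpha_n,c)$.
\end{lem}

\begin{proof}
The curve $c$ has a projection to $\Sigma$ because $P_1>0$. By \eqref{eq:phi}, (C1) and (C2), its distance from $\alpha_n$ tends to infinity. Each boundary curve of $\Sigma(\alpha_n,c)$ is disjoint from both $\alpha_n$ and $c$. By (C3), for large $n$ all these boundary curves can be isotoped off $\Sigma$. So $\Sigma$ lies either inside or outside $\Sigma(\alpha_n,c)$. It contains $\alpha_n$, which meets $c$ essentially, and therefore it lies inside.
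\end{proof}

\subsection{Construction of traps}

\begin{prop}\label{prop:traps}
Fix the surface $S$ and a connected quiver $Q_0$ with three vertices, two of which are joined by at least three arrows. There is a sequence of mutation words $w_1,w_2,\dots$ such that:
\begin{itemize}
\item[(i)] each $w_j$ turns every mutable configuration in $S$ with quiver $Q_0$ into a trap;
\item[(ii)] each quiver $w_j(Q_0)$ is connected, and its number of arrows tends to infinity with $j$.
\end{itemize}
\end{prop}

\begin{proof}
A reduced configuration with quiver $Q_0$ can be drawn with a fixed number of crossings. Hence there are only finitely many of them up to diffeomorphism of $S$.

Apply Section \ref{ssec:alternating} to each mutable one, with $(x,y)$ the pair joined by at least three arrows. The mutations involved depend only on $Q_0$. Choose $n$ so that $P_n\geq3$ and Lemma \ref{lem:fill} holds for all these configurations. Now reorder the resulting triple as
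\[
(x^*,y^*,c^*)=(\alpha_n,\,c,\,-\alpha_{n-1}).
\]
We have $|\ip{x^*}{y^*}|=P_n\geq3$ and $\ip{c^*}{x^*}\neq0$. Moreover $c^*\subset\Sigma$, so $c^*$ can be isotoped into $\Sigma(x^*,y^*)$.

Apply Section \ref{ssec:alternating} again, to these new triples. Steps and swaps preserve both $c^*$ and $\Sigma(x^*,y^*)$. By Lemma \ref{lem:trap}, all sufficiently long sequences of steps turn each of the finitely many triples into a trap. The intersection numbers with $c^*$ tend to infinity along the way. Mutation preserves connectedness, so (ii) holds as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Some connected component of $Q_\beta$ has an infinite mutation class. It has at least three vertices, and the arrow multiplicities in its class are unbounded. Hence some quiver $Q^*$ in the class of $Q_\beta$ has a full subquiver $Q_0$ as in Proposition \ref{prop:traps}. All fillings in $\cL_\beta$ are diffeomorphic to one surface $S$. Let $w_j$ be the words given by that proposition, and set $Q_j=w_j(Q^*)$. Infinitely many of these quivers are pairwise non-isomorphic.

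Let $(L,\Gamma)\in\cL_\beta$ have quiver $Q_j$. Undoing the mutations of $w_j$ turns $\Gamma$ into a mutable configuration with quiver $Q^*$. Thus three curves of $\Gamma$ are obtained by applying $w_j$ to a mutable configuration with quiver $Q_0$. These three curves form a trap. They bound compressing disks, and each has non-zero algebraic intersection with another, so none is contractible. By Theorem \ref{thm:A}, $L$ is not decomposable. This proves (i).

For (ii), stack the cobordism above the three disks, which are compact. The resulting filling is a surface $S'\supset S$ in which the same curves bound the same compressing disks. They are still non-contractible, by their intersection numbers. The definition of a trap applies to $S'$, so Theorem \ref{thm:A} again excludes decomposability.

Finally, Theorem \ref{thm:CG} realizes every $Q_j$. Fillings with non-isomorphic quivers have different seeds, so they are not Hamiltonian isotopic. Disk surgery preserves the smooth isotopy class \cite{Yau}, so all of them are smoothly isotopic to the initial filling, which is decomposable.\hfill$\Box$

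\begin{proof}[Proof of Corollary \ref{cor:positroid}]
The positroid braid of the top stratum is $(s_{k-1}\cdots s_1)^n$ \cite[Section 2.1]{CLSW}. Its $(-1)$-closure is $\La_\beta$ for $\beta=(s_{k-1}\cdots s_1)^{n-k}$, and $Q_\beta$ is mutation equivalent to the mutable part of the quiver of $\Gr(k,n)$. This class is infinite exactly when $(k-2)(n-k-2)>4$ \cite[Section 12]{FST}. Theorem \ref{thm:B} therefore applies. Fillings given by Demazure weaves are decomposable \cite{CGGS,CL}, and they remain so after adding the trace of any Legendrian isotopy.
\end{proof}

\end{document}
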